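# The pro-$p$ double shuffle group is the pro-$p$ Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drinfeld associators satisfy the double shuffle relations, and the converse is a long-standing conjecture. We prove the converse for pro-$p$ elements: for every prime $p$, the pro-$p$ double shuffle group of Enriquez and Furusho equals the pro-$p$ Grothendieck–Teichmüller group. We prove the same for the Kashiwara–Vergne group. Both results follow from a rigidity theorem, which deduces the pentagon equation from its abelianization along the diagonal. The conjecture over a field is not proved here; we show that it is equivalent to the Zariski density of the integral points.

## 1. Introduction

### 1.1. The question and what was known

Every associator satisfies the regularized double shuffle relations. Furusho proved this [F2], and Enriquez and Furusho gave a second proof [EF2]. The central question is the converse: *do the double shuffle relations imply the pentagon equation?* The recent proof of the Deligne–Drinfeld conjecture [O, W, Hi] shows that the pentagon generates all motivic relations among multiple zeta values. Those proofs start from the pentagon, and they leave the double shuffle question open.

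Fix a prime $p$. Let $\Gamma$ be the free pro-$p$ group on $X,Y$, viewed inside its pro-unipotent completion $\Gamma(\mathbb Q_p)$. Fix a rational associator $\Phi_0(x,y)$ with parameter $1$. For $f\in\Gamma(\mathbb Q_p)$ put
$$\Phi_0\cdot f=f(\Phi_0e^x\Phi_0^{-1},e^y)\,\Phi_0 .$$
A pair $(\lambda,f)\in\mathbb Q_p^\times\times\Gamma(\mathbb Q_p)$ lies in $\mathsf{GT}(\mathbb Q_p)$ if $\Phi_0\cdot f$ is an associator with parameter $\lambda$. It lies in $\mathsf{DMR}^{\rm B}(\mathbb Q_p)$ if $\Phi_0\cdot f$ belongs to Racinet's double shuffle set $\mathsf{DMR}_\lambda(\mathbb Q_p)$. Both are groups and are independent of $\Phi_0$ [Dr, EF3]. Their pro-$p$ versions are
$$\mathrm{GT}_p=\mathsf{GT}(\mathbb Q_p)\cap(\mathbb Z_p^\times\times\Gamma),\qquad \mathrm{DMR}^{\rm B}_p=\mathsf{DMR}^{\rm B}(\mathbb Q_p)\cap(\mathbb Z_p^\times\times\Gamma).$$
These are the groups that receive the Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$.

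The following was known.

* Enriquez and Furusho [EF3] introduced $\mathrm{DMR}^{\rm B}_p$, proved $\mathrm{GT}_p\subset \mathrm{DMR}^{\rm B}_p$, and computed the discrete analogue.
* $\mathsf{GT}_1$ embeds in the Kashiwara–Vergne group $\mathsf{KV}$ [AT, AET]. So does the unipotent part of the double shuffle group [S2, EF4, Re]. Alekseev and Torossian conjectured that the first embedding is onto, up to inner automorphisms.
* The double shuffle and Kashiwara–Vergne equations have been related to quotients of the pentagon equation [K, HR, M].

To my knowledge, reverse inclusions were known only in bounded weight or depth and in the discrete case. Even the duality relation is not known to follow from the double shuffle relations over a field [Ba].

### 1.2. Results

**Theorem A.** *Let $p$ be any prime.*

1. $\mathrm{DMR}^{\rm B}_p=\mathrm{GT}_p$.
2. *Let $f\in[\Gamma,\Gamma]$. If the automorphism $X\mapsto fXf^{-1}$, $Y\mapsto Y$ belongs to $\mathsf{KV}(\mathbb Q_p)$ up to an inner automorphism, then $(1,f)\in\mathrm{GT}_p$.*

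All subgroups, including commutator subgroups, are taken closed. Let $PB_n$ be the pro-$p$ pure braid group, with generators $x_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}$. For $f\in[\Gamma,\Gamma]$ write
$$f_{1,2,3}=f(x_{12},x_{23}),\quad f_{2,3,4}=f(x_{23},x_{34}),\quad f_{12,3,4}=f(x_{13}x_{23},x_{34}),$$
$$f_{1,23,4}=f(x_{12}x_{13},x_{24}x_{34}),\quad f_{1,2,34}=f(x_{12},x_{23}x_{24}).$$
Drinfeld's pentagon equation is $P_f=1$, where
$$P_f=f_{1,23,4}^{-1}\,f_{2,3,4}^{-1}\,f_{1,2,34}\,f_{12,3,4}\,f_{1,2,3}^{-1}\in PB_4 .$$
Let $N$ be the normal closure of $x_{23}$ in $PB_4$. One always has $P_f\in N$.

**Theorem B.** *Let $f\in[\Gamma,\Gamma]$. Suppose that*

* (a) *$fXf^{-1}Y$ is conjugate to $XY$ in $\Gamma$;*
* (b) $P_f\in[N,N]$.

*Then $P_f=1$, and $(1,f)\in\mathrm{GT}_p$.*

Condition (b) is the pro-$p$ form of the "emergent" pentagon equation of [K].

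**Corollary C.** *Let $G=\mathrm{DMR}^{\rm B}_p$. Let $G^n$ consist of the $(1,f)\in G$ with $f$ in the $n$-th lower central subgroup of $\Gamma$.*

1. *Every element of $G$ satisfies the duality, hexagon and pentagon equations.*
2. *The Lie algebra $\bigoplus_n(G^n/G^{n+1})\otimes\mathbb Q_p$ is free on one generator in each odd degree $\ge3$. The image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ has finite index in every $G/G^n$.*
3. *The group schemes $\mathsf{DMR}^{\rm B}$ and $\mathsf{GT}$ are equal if and only if $G$ is Zariski dense in $\mathsf{DMR}^{\rm B}_{\mathbb Q_p}$, for one prime or equivalently for all primes.*

I do not prove the density in (3), so the conjecture over a field remains open.

The proof uses integrality as follows. If $P_f\neq1$, its leading term is a $\mathbb Z_p$-valued *measure* on $\Gamma^m$ with $m\geq2$. The two fibrations of the configuration space of two points give this measure two cyclic symmetries. They differ by a conjugation, so the measure is supported on commuting tuples. The next term of $P_f$ shows that these tuples lie on simple loops. Simple loops in a pair of pants are peripheral, and a last argument excludes those.

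## 2. Preliminaries

We write ${}^ga=gag^{-1}=\mathrm{Ad}_g(a)$.

### 2.1. Measures

For a profinite space $S$, let $\mathbb Z_p[[S]]$ be the module of $\mathbb Z_p$-valued measures. Put $M_k=\mathbb Z_p[[\Gamma^k]]$ and $\Lambda=M_1$. We use two standard facts about free pro-$p$ groups.

**(F1)** The centralizer of an element $a\ne1$ of $\Gamma$ is isomorphic to $\mathbb Z_p$. Hence $a$ and $a^\alpha$ have the same centralizer for $\alpha\ne0$. A member of a basis generates its own centralizer.

**(F2)** If $a,b$ is a basis of $\Gamma$, then $\Lambda=\mathbb Z_p\langle\langle a-1,b-1\rangle\rangle$. So every $e\in\mathbb Z_p[[\Gamma\times S]]$ is uniquely $e_0+(a-1)e_1+(b-1)e_2$, with $e_0\in\mathbb Z_p[[S]]$ and $e_1,e_2\in\mathbb Z_p[[\Gamma\times S]]$. This applies to $M_k$ with $\Gamma$ acting by simultaneous left translation.

**Lemma 1.** *Let $\mathbb Z_p$ act continuously on a profinite space, and freely on a stable open subset $O$. A measure whose restriction to $O$ is invariant vanishes on $O$.*

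*Proof.* A compact open set $V\subset O$ is stable under an open subgroup $H\subset\mathbb Z_p$. Since $H$ acts freely, $V\cong H\times V/H$ [RZ, §5.6]. So for every $k$, the set $V$ is a disjoint union of $p^k$ translates of one clopen set. Its measure is therefore divisible by every $p^k$. ∎

**Lemma 2.** *Two elements of $\Gamma$ that are conjugate in $\mathbb Q_p\langle\langle X-1,Y-1\rangle\rangle^\times$ are conjugate in $\Gamma$.*

*Proof.* The quotient of $\Lambda$ by the closed span of commutators is the product of copies of $\mathbb Z_p$ indexed by cyclic words in $X-1,Y-1$. It embeds in the corresponding quotient over $\mathbb Q_p$, so the two elements have the same image in it. Hence they are conjugate in every finite quotient of $\Gamma$, and by compactness in $\Gamma$. ∎

### 2.2. The group $N$

Let $d_i:PB_4\to PB_3$ erase strand $i$, and identify $X,Y$ with $x_{12},x_{23}\in PB_3$. Put
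$$u=x_{12},\qquad t=x_{23},\qquad v=x_{24}.$$
The group $F=\ker d_2$ is free pro-$p$ on $u,t,v$. The group $F'=\ker d_3$ is free pro-$p$ on $x_{13},t,x_{34}$. The maps $d_3:F\to\Gamma$ and $d_2:F'\to\Gamma$ send these bases to $X,1,Y$, and both have kernel $N=F\cap F'$. Since $f(X,1)=f(1,Y)=1$, direct substitution gives
$$d_iP_f=1\qquad(i=1,2,3,4).\tag{1}$$

Define $\Delta:\Gamma\to PB_4$ by $\Delta(X)=x_{12}x_{13}$ and $\Delta(Y)=x_{24}x_{34}$. Its image commutes with $t$, and $d_2\Delta=d_3\Delta=\mathrm{id}$.

Let $s:\Gamma\to F$ and $s':\Gamma\to F'$ be any homomorphic sections. Put
$$t_\gamma=s(\gamma)\,t\,s(\gamma)^{-1},\qquad t'_\gamma=s'(\gamma)^{-1}\,t\,s'(\gamma).$$
Then
$$t'_\gamma={}^{n(\gamma)}t_\gamma,\qquad\text{where } n(\gamma)=s'(\gamma)^{-1}\Delta(\gamma)s(\gamma)^{-1}\in N.\tag{2}$$

Since $F$ is the free product of $s(\Gamma)$ and $\langle t\rangle$, the group $N$ is free pro-$p$ on the profinite family $(t_\gamma)$. With $T_\gamma=t_\gamma-1$, every element of $\mathbb Z_p[[N]]$ has a unique Magnus expansion
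$$\sum_{k\ge0}\int T_{g_1}\cdots T_{g_k}\,de_k(g),\qquad e_k\in M_k .$$
The same holds for $T'_\gamma=t'_\gamma-1$. Conjugation by $s(\Gamma)$ acts on the first expansion by left translations. Conjugation by $s'(\Gamma)$ acts on the second by right translations.

Let $N_k$ consist of the $n\in N$ for which $n-1$ lies in the closed $k$-th power of the augmentation ideal. These are characteristic subgroups, with $N_2=[N,N]$, $[N_i,N_k]\subset N_{i+k}$ and $\bigcap N_k=1$.

The *leading term* embeds $N_k/N_{k+1}$ in $M_k$, and identifies $N/N_2$ with $\Lambda$. It is independent of the sections and is the same for both expansions. On leading terms:

* $F$ acts by left translation, $F'$ by right translation, and $\Delta(\gamma)$ by simultaneous conjugation by $\gamma$;
* an endomorphism of $F$ fixing $t$ acts by push-forward along the induced endomorphism of $\Gamma$.

### 2.3. The de Rham side

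Let $U=\mathbb Q_p\langle\langle x,y\rangle\rangle$, let $\mathfrak f\subset U$ be the Lie series, and put $z=x+y$. For $a\in U$ with constant term $\varepsilon(a)$, write
$$a-\varepsilon(a)=xa^x+ya^y=a_xx+a_yy,\qquad \eta(a,b)=a_x\,x\,b^x+a_y\,y\,b^y .$$

Let $\mathfrak t_4$ be the completed infinitesimal braid Lie algebra, and let $\mathfrak n$ be the ideal generated by $t_{23}$. For $L\in\mathfrak f$ put $L_{(2)}=L(t_{12},t_{24})$ and $L_{(3)}=L(t_{13},t_{34})$. Identify $U$ with $\mathfrak n/[\mathfrak n,\mathfrak n]$ by $a\mapsto a(\mathrm{ad}\,t_{12},\mathrm{ad}\,t_{24})t_{23}$. Modulo $[\mathfrak n,\mathfrak n]$,
$$[L_{(2)},a]=La,\qquad [L_{(3)},a]=-aL,\qquad [L_{(2)},K_{(3)}]=-\eta(L,K).\tag{3}$$
The second formula holds because the two actions commute and $t_{12}+t_{13}$, $t_{24}+t_{34}$ commute with $t_{23}$. The third holds on generators by the braid relations and extends by the Jacobi identity.

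Define $j(X)=\Phi_0e^x\Phi_0^{-1}$ and $j(Y)=e^y$. This identifies $\mathbb Q_p\langle\langle X-1,Y-1\rangle\rangle$ with $U$. We use the following standard properties of an associator [Dr, BN].

* The element $j(XY)$ is conjugate to $e^z$.
* There is a continuous homomorphism $j_4:PB_4\to\exp\mathfrak t_4$, compatible with $j$ under erasing strands. The element $j_4(t)$ is conjugate to $e^{t_{23}}$ under $\exp\mathfrak n$.
* The element $j_4(P_f)$ is conjugate to the pentagon defect of $\Phi=\Phi_0\cdot f$, namely
$$(\Phi_{2,3,4}\Phi_{1,23,4}\Phi_{1,2,3})^{-1}\,\Phi_{1,2,34}\Phi_{12,3,4}.$$

In particular, $j_4$ induces the injection $j:\Lambda\to U$ from $N/[N,N]$ to $\mathfrak n/[\mathfrak n,\mathfrak n]$.

## 3. Simple loops are peripheral

The first lemma is a form of a criterion of Schneps [S1].

**Lemma 3.** *Let $l$ be a nonzero linear form in $x,y$. If $K\in\mathfrak f$ is homogeneous of degree $\ge2$ and $K\in lU+Ul$, then $K\in[l,\mathfrak f]$.*

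*Proof.* Change basis so that $l=x$. Encode $x^{a_0}y\cdots yx^{a_r}$ by $s_0^{a_0}\cdots s_r^{a_r}$. Products of $r$ elements $\mathrm{ad}_x^ky$ become the monomials in $u_i=s_{i-1}-s_i$, and $\mathrm{ad}_x$ becomes multiplication by $u_1+\dots+u_r$.

The hypothesis says that each component of $K$ vanishes when $s_0=s_r=0$, that is, on $\sum u_i=0$. So $K=[x,K']$ with $K'$ in the algebra generated by the $\mathrm{ad}_x^ky$. The Dynkin projector for these generators commutes with $\mathrm{ad}_x$ and fixes $K$. Applying it makes $K'$ a Lie element. ∎

**Proposition 4.** *Suppose $\ell\in\Gamma$ has lifts to $F$ and to $F'$ that commute modulo $[N,N]$. Then $\ell$ is conjugate to a $\mathbb Z_p$-power of $X$, $Y$ or $XY$.*

*Proof.* Assume $\ell\ne1$ and put $L=\log j(\ell)$. By (3), the existence of commuting lifts of $L$ modulo $[\mathfrak n,\mathfrak n]$ is equivalent to
$$\eta(L,L)=La+bL\quad\text{for some }a,b\in U.\tag{4}$$
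So (4) holds, and it is preserved when $L$ is rescaled or conjugated by $\exp\mathfrak f$. Let $l$ be the lowest homogeneous part of $L$, of degree $n$.

*Suppose $n\ge2$.* By the Poincaré–Birkhoff–Witt theorem, $l$ is not a product of two homogeneous elements of positive degree. In particular $l_x,l_y$ are linearly independent, and so are $l^x,l^y$.

Let $k$ be the lowest degree occurring in $(a,b)$. If $k<n-1$, then $la_k+b_kl=0$. For $k=0$, these constants can be removed from $(a,b)$. For $k>0$, the equation makes $b_k$ a left factor of $l$, which is impossible. We may therefore assume $\eta(l,l)=la+bl$ with $a,b$ of degree $n-1$. Separating words by their middle letter gives
$$l_x\otimes(l^x-a)=b\otimes l^x,\qquad l_y\otimes(l^y-a)=b\otimes l^y .$$
So $b$ is a multiple of both $l_x$ and $l_y$, and $b=0$. Then $l^x=a=l^y$, a contradiction.

*Hence $l=\alpha x+\beta y$.* The linear part of (4) says that $\alpha^2x+\beta^2y$ is a multiple of $l$. After rescaling, $l\in\{x,y,z\}$ and $\eta(l,l)=l$.

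Let $K$, of degree $k\geq2$, be the lowest part of $L-l$. Write $\eta(L,L)-L=La+bL$. The left side starts in degree $k$, with the term $\eta(l,K)+\eta(K,l)-K$.

If the lowest part of $(a,b)$ has degree $i<k-1$, then $la_i+b_il=0$. So this part is a pair of opposite constants or has the form $(cl,-lc)$. We remove it by subtracting those constants, or $(cL,-Lc)$. Repeating this gives
$$\eta(l,K)+\eta(K,l)-K\in lU+Ul .$$
For $l=x$ or $y$, the first two terms lie in $lU+Ul$. For $l=z$, both equal $K$. In all cases $K\in lU+Ul$, and by Lemma 3 a conjugation removes $K$.

By induction, $L$ is conjugate to a multiple of $x$, $y$ or $z$. For the original $L$, the multiplier lies in $\mathbb Z_p$, as one sees in the abelianization. Lemma 2 finishes the proof. ∎

## 4. Proof of Theorem B

Put $P=P_f$ and suppose $P\ne1$. By (b), $P\in N_m\setminus N_{m+1}$ for some $m\ge2$. Let $\kappa\in M_m$ be its leading term. We shall show that $\kappa=0$, which is a contradiction.

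### Step 1. Two automorphisms of $F$

By (a), $fXf^{-1}Y={}^h(XY)$ for some $h\in\Gamma$. Multiplying $h$ on the right by a power of $XY$, we arrange $h(X,1)=1$. Put
$$\tilde Y=f^{-1}Yf,\qquad \tilde Z=X\tilde Y={}^{f^{-1}h}(XY).$$
Let $D_X$ be the automorphism $(X,Y)\mapsto(X,\tilde Y)$, and let $D_Y=\mathrm{Ad}_f\circ D_X$. Both preserve the conjugacy classes of $X$, $Y$ and $XY$.

Put $w=utv$. Let $\delta(\gamma)$ be conjugation by $\Delta(\gamma)$ on $F$. Consider the full twists $\tau_L=x_{12}x_{13}x_{23}=t\Delta(X)$ and $\tau_R=x_{23}x_{24}x_{34}=t\Delta(Y)$.

* $\tau_L$ centralizes $\langle u,t\rangle$ and acts on $\langle ut,v\rangle$ as $\mathrm{Ad}_{ut}$. Indeed $(ut)^{-1}\tau_L=\sigma_2^{-1}\sigma_1^2\sigma_2$ commutes with $v=\sigma_2^{-1}\sigma_3^2\sigma_2$.
* $\tau_R$ centralizes $\langle t,v\rangle$ and acts on $\langle u,tv\rangle$ as $\mathrm{Ad}_{tv}$. Indeed $(tv)^{-1}\tau_R=x_{34}$ commutes with $u$.

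Hence every $\delta(\gamma)$ preserves the conjugacy classes of $u,v,w$. Also $\delta(Y)w=vut$ and ${}^{\tau_L}(vut)=w$, so
$$\zeta:=\mathrm{Ad}_t\circ\delta(XY)\quad\text{fixes } t \text{ and } w.\tag{5}$$

We now glue copies of $D_X$ and $D_Y$, in the manner of [AET].

* Let $\theta_L$ be $D_Y$ on the group with basis $(u,t)$, and $\mathrm{Ad}_{h(u,t)}\circ D_X$ on the group with basis $(ut,v)$.
* Note that $f_{2,3,4}=f(t,(tv)^{-1})$. Let $\theta_R$ be $D_X$ on the group with basis $(t,(tv)^{-1})$, and $\mathrm{Ad}_{f_{2,3,4}}^{-1}\circ D_Y$ on the group with basis $(u,tv)$.

The two prescriptions agree on $ut$, respectively on $tv$. So they define endomorphisms of $F$. These are automorphisms, because they are trivial on the abelianization.

Both fix $t$ and preserve the conjugacy classes of $u,v,w$. On $\Gamma=F/N$ they induce $D_X$ and $D_Y$ respectively. By the description of the twists, $\theta_L$ commutes with $\delta(X)$, and $\theta_R$ commutes with $\delta(Y)$.

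Let $\tilde u,\tilde v,\tilde w$ be the images of $u,v,w$ under $\theta_L$, and put
$$Q=\delta(f)^{-1}\theta_R\theta_L^{-1}.$$
This automorphism fixes $t$ and is trivial on $\Gamma$. Since $f_{12,3,4}$ commutes with $u$, the definition of $P$ gives $Q(\tilde u)={}^P\tilde u$. By (F1), we can write $Q(\tilde v)={}^{Pb}\tilde v$ and $Q(\tilde w)={}^{Pd}\tilde w$ with $b,d\in N$. Applying $Q$ to $\tilde ut\tilde v=\tilde w$ and eliminating $\tilde u$ gives
$$t^{-1}P^{-1}tP=({}^{\tilde v\tilde w^{-1}}d)\,({}^{\tilde v}d)^{-1}\,({}^{\tilde v}b)\,b^{-1}.\tag{6}$$

The left side lies in $N_{m+1}$. If $b,d\in N_k$ with $k\le m$, their leading terms satisfy
$$(\tilde Z^{-1}-1)d=(\tilde Y^{-1}-1)b$$
for the left translation action. Both then vanish by (F2). Therefore $b,d\in N_{m+1}$, and
$$Q=\mathrm{Ad}_P\quad\text{on }F/N_{m+1}.\tag{7}$$

### Step 2. Two cyclic symmetries

On each $\Gamma^k$ define
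$$\rho(g)=(g_1^{-1}g_2,\dots,g_1^{-1}g_k,g_1^{-1}),\qquad \rho'(g)=(g_2g_1^{-1},\dots,g_kg_1^{-1},g_1^{-1}).$$
Then $\rho'=\rho c$, where $c$ conjugates all entries by $g_1$. Let $C_k\subset\Gamma^k$ be the closed set of commuting tuples. It is stable under $\rho$ and $\rho'$.

Choose for $s$ the section with image $\langle\tilde v,\tilde w\rangle$. Let $\kappa_1\in M_{m+1}$ be the next term in the expansion of $P$. Since $m\ge2$, modulo degree $m+3$ the left side of (6) is
$$1+(1-T_1)[T_1,\kappa+\kappa_1].$$
In the same range, the right side is $1$ plus a sum of differences of left translates.

Push forward by $(g_0,\dots,g_k)\mapsto(g_0^{-1}g_1,\dots,g_0^{-1}g_k)$. This kills those differences, sends $T_1e$ to $e$, and sends $eT_1$ to $\rho_*e$. So $\rho_*\kappa=\kappa$, which is the usual cyclic symmetry of Milnor invariants. Moreover $\kappa_1-\rho_*\kappa_1$ is the push-forward of $T_1[T_1,\kappa]$.

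Next let $\iota$ be the automorphism of $PB_4$ induced by $\sigma_i\mapsto\sigma_{4-i}$. It fixes $t$ and interchanges
$$x_{12}\leftrightarrow x_{34},\qquad x_{13}x_{23}\leftrightarrow x_{23}x_{24},\qquad x_{12}x_{13}\leftrightarrow x_{24}x_{34}.$$
The element $f^*=f(Y,X)^{-1}$ also satisfies (a). The automorphism $\mathrm{Ad}_{\Delta(f)}^{-1}\circ\iota$ fixes $t$, maps $F$ onto $F'$, and maps $P_{f^*}$ to $P^{-1}$.

Transporting (6) for $f^*$ gives the same kind of identity for $P^{-1}$, with conjugating elements in the image of a section $s':\Gamma\to F'$. Let $\kappa_1'$ be the next term of $P$ in the expansion given by $s'$. The same argument with right translations applies. Altogether:
$$\rho_*\kappa=\kappa=\rho'_*\kappa,\tag{8}$$
$$\text{if }\operatorname{supp}\kappa\subset C_m,\text{ then }\kappa_1-\rho_*\kappa_1\text{ and }\kappa_1'-\rho'_*\kappa_1'\text{ are supported on }C_{m+1}.\tag{9}$$

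### Step 3. The support of $\kappa$ consists of commuting tuples

By (8), $\kappa$ is invariant under $c$. Conjugation by $g_1^\alpha$ extends $c$ to an action of $\mathbb Z_p$. By (F1), this action is free wherever $g_1$ fails to commute with some entry. By Lemma 1, $g_1$ commutes with all entries at every point of $\operatorname{supp}\kappa$.

Any nontrivial tuple can be rotated by $\rho$ until $g_1\ne1$. If it is in the support, all its entries then lie in the abelian centralizer of $g_1$. Hence $\operatorname{supp}\kappa\subset C_m$.

### Step 4. The support of $\kappa$ is peripheral

Call a tuple *peripheral* if its entries lie in a single conjugate of $\langle X\rangle$, $\langle Y\rangle$ or $\langle XY\rangle$. Peripheral tuples form a closed set, stable under $\rho$ and under conjugation.

Put $g_0=g_{m+1}=1$. Call $g\in\Gamma^m$ *thin* if at least $m$ of the vertices $g_0,\dots,g_m$ coincide. This property is also stable under $\rho$.

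**Claim.** *A commuting tuple $g^\circ$ that is neither peripheral nor thin is not in $\operatorname{supp}\kappa$.*

After a rotation we may assume $g_1^\circ\ne1$. Choose $1\le i\le m$ with $g^\circ_i\ne g^\circ_{i+1}$. Let $A=\langle\ell\rangle$ be the centralizer of $g_1^\circ$; it contains all the entries. Because $g^\circ$ is not thin, both $g^\circ$ and $\rho g^\circ$ have at least two nontrivial entries.

*A function detecting self-intersection.* For $a,b\in A$, let $e(a,b)\in\Lambda$ be the class of $s'(b)^{-1}s(a)s'(b)s(a)^{-1}$. Its total mass is the linking number of strands $2$ and $3$ in a commutator, so it is zero.

Changing the two lifts of $\ell$ changes $e(\ell,\ell)$ by an arbitrary element of $(\ell-1)\Lambda+\Lambda(\ell-1)$. By Proposition 4, $e(\ell,\ell)$ is not in this closed submodule. So there is a locally constant, $A$-bi-invariant function $\chi:\Gamma\to\mathbb Z_p$ with $\langle e(\ell,\ell),\chi\rangle\ne0$. Subtracting a constant, we may assume $\chi|_A=0$.

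Pairing with $\chi$ is a homomorphism $N\to\mathbb Z_p$ that is invariant under conjugation by $s(A)$ and $s'(A)$. Thus $B(a,b)=\langle e(a,b),\chi\rangle$ is $\mathbb Z_p$-bilinear, and it is nonzero whenever $a,b\ne1$.

Let $\nu(\gamma)\in\Lambda$ be the class of the element $n(\gamma)$ in (2), and put $q(\gamma)=\langle\nu(\gamma),\chi\rangle$. The identity $n(ab)=s'(b)^{-1}n(a)s(a)s'(b)n(b)s(a)^{-1}$ gives
$$q(ab)=q(a)+q(b)+B(a,b)\qquad(a,b\in A).$$
Hence the continuous function
$$\omega(g)=q(g_{i+1})-q(g_i)-q(g_1^{-1}g_{i+1})+q(g_1^{-1}g_i)$$
satisfies
$$\omega(g^\circ)=B\big(g_1^\circ,(g_i^\circ)^{-1}g^\circ_{i+1}\big)\ne0.\tag{10}$$

*Comparison of the next terms.* By (2), $T'_\gamma=T_\gamma+[\nu(\gamma),T_\gamma]+\cdots$. Therefore
$$R:=\kappa_1-\kappa_1'=\sum_{k=0}^mR_k,\qquad R_k=\int T_{g_1}\cdots T_{g_k}\big(\nu(g_{k+1})-\nu(g_k)\big)T_{g_{k+1}}\cdots T_{g_m}\,d\kappa(g).$$

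Choose an open normal subgroup $H_0\subset\Gamma$ with two properties.

* The function $\chi$ factors through $\Gamma/H_0$.
* If $a$ is a nontrivial entry of $g^\circ$ or $\rho g^\circ$, then no element of $aH_0$ commutes with an element of $\operatorname{supp}\chi$.

The second is possible by compactness, because the centralizer $A$ of $a$ misses $\operatorname{supp}\chi$.

Let $H\subset H_0$ be open and normal in $\Gamma$. Let $V\subset g^\circ H_0^m$ be a coset of $H^m$ that meets $C_m$. Define a function on $\Gamma^{m+1}$ by
$$\xi(g_1,\dots,g_i,\gamma,g_{i+1},\dots,g_m)=1_V(g)\,\chi(\gamma).$$
It vanishes on $C_{m+1}$. It is invariant under $c$, since the entries of $g\in V$ commute modulo $H$ and $g_1\in AH_0$. Thus $\xi\circ\rho^{-1}=\xi\circ\rho'^{-1}$, and (9) gives
$$\langle R,\xi\rangle=\langle R,\xi\circ\rho^{-1}\rangle.\tag{11}$$

Only $R_i$ contributes to the left side. Indeed, at a point of $\operatorname{supp}R_k\cap\operatorname{supp}\xi$ with $k\ne i$, the entry $\gamma$ would commute with all but at most one entry of $g$. The choice of $H_0$ excludes this.

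The function $\xi\circ\rho^{-1}$ has the same form as $\xi$, with $\rho V$ in place of $V$ and $i-1$ in place of $i$. So only $R_{i-1}$ contributes to the right side. Using $\rho_*\kappa=\kappa$, equation (11) becomes
$$\int_V\omega\,d\kappa=0 .$$
This also holds for cosets $V$ that miss $C_m$, by Step 3. So the measure $\omega\kappa$ vanishes near $g^\circ$. By (10), so does $\kappa$. The Claim is proved.

*Thin tuples.* Suppose a non-peripheral tuple lies in $\operatorname{supp}\kappa$. It is thin by the Claim, so after a rotation it is $(a,\dots,a)$ with $a\neq1$. Choose a clopen neighbourhood $O$ of $a$ such that $1\notin O$ and $O^m$ contains no peripheral tuple. By the Claim, and because $m\ge2$, the measure $\kappa|_{O^m}$ is supported on the diagonal.

For any clopen $O'\subset O$, the homomorphism $N\to\langle t\rangle$, $t_\gamma\mapsto t^{1_{O'}(\gamma)}$, kills $P\in[N,N]$. The degree $m$ term of the expansion gives $\kappa(O'^m)=0$. So $\kappa|_{O^m}=0$, a contradiction. Thus $\kappa$ is supported on peripheral tuples.

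### Step 5. A cycle condition

From now on $\Gamma$ acts on $M_k$ by simultaneous conjugation, unless stated otherwise. We show that
$$(X-1)\kappa=(\tilde Z-1)\beta\quad\text{for some }\beta\in M_m.\tag{12}$$

Work on $F/N_{m+1}$. By (7), $\theta_L=\mathrm{Ad}_P^{-1}\,\delta(f)^{-1}\theta_R$. Since $\theta_L$ commutes with $\delta(X)$ and $\theta_R$ commutes with $\delta(Y)$,
$$\theta_L\,\delta(XY)\,\theta_L^{-1}=\mathrm{Ad}_{E}\,\delta(\tilde Z),$$
where $E\in N_m$ has leading term $X(\tilde Y-1)\kappa=(\tilde Z-X)\kappa$.

Put $\theta=\delta(h^{-1}f)\theta_L$ and $E'=\delta(h^{-1}f)(E)$. Then $\theta\zeta\theta^{-1}=\mathrm{Ad}_{E'}\,\zeta$. The automorphism of $\Gamma$ induced by $\theta$ fixes $XY$, so $\theta(w)={}^nw$ for some $n\in N$.

Evaluate the last identity on $\theta(w)$ and use (5). It shows that $n^{-1}E'\zeta(n)$ commutes with $w$ modulo $N_{m+1}$. Left translation by $XY$ fixes no nonzero element of any $M_k$ with $k\geq1$, by (F2). Hence
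$$n\,\zeta(n)^{-1}\equiv E'\pmod{N_{m+1}}.\tag{13}$$

Let $r:F\to\langle t,w\rangle$ be the retraction that kills $u$. By (5), replacing $n$ by $n\,r(n)^{-1}$ preserves (13). So we may assume $r(n)=1$.

Suppose $n\in N_k$ with $k<m$. By (13), its leading term is invariant under conjugation by $XY$. By Lemma 1 it is supported on $\langle XY\rangle^k$, where $r$ acts as the identity. Since $r(n)=1$, this leading term is zero.

Hence $n\in N_m$. Now (13) says that $(\tilde Z-X)\kappa\in(\tilde Z-1)M_m$, which gives (12).

### Step 6. Conclusion

Outside the peripheral set, $\beta$ is invariant under $\langle\tilde Z\rangle$, which acts freely there. By Lemma 1, $\beta$ is also supported on peripheral tuples.

Let $a\in\{X,\tilde Y,\tilde Z\}$ and $A=\langle a\rangle$. The images of the three groups $A^m$ in $(\Gamma^{\rm ab})^m$ meet pairwise only at the origin. Take a clopen subset of $(\Gamma^{\rm ab})^m$ that meets only the image of the chosen $A^m$, say in $K\subset A^m\setminus\{1\}$. Restrict (12) to its preimage, which is stable under conjugation. By (F1), the peripheral tuples in this preimage form the $\Gamma$-space $\Gamma/A\times K$.

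Lift the restricted measures to $\hat\kappa,\hat\beta\in\mathbb Z_p[[\Gamma\times K]]$. Then
$$(X-1)\hat\kappa-(\tilde Z-1)\hat\beta=e\,(a-1)$$
for some $e$. Using (F2), write
$$e=e_0+(X-1)e_1+(\tilde Z-1)e_2,\qquad a-1=(X-1)a_1+(\tilde Z-1)a_2 .$$
By uniqueness, $\hat\kappa=a_1e_0+e_1(a-1)$. For $a=X,\tilde Y,\tilde Z$ one has $a_1=1,-\tilde Y,0$ respectively. So the restriction of $\kappa$ is supported on $A^m$ in the first two cases and vanishes in the third. Therefore
$$\operatorname{supp}\kappa\subset\langle X\rangle^m\cup\langle\tilde Y\rangle^m .$$

By (1), the endomorphisms of $F$ that kill $v$ or $u$ both kill $P$. So the push-forwards of $\kappa$ under $Y\mapsto1$ and under $X\mapsto1$ vanish. The first shows that $\kappa$ is supported on $\langle\tilde Y\rangle^m$. The second map is injective there, so $\kappa=0$. This contradiction proves $P_f=1$.

Finally, let $\alpha[x,y]$ be the quadratic term of $j(f)$. In degree three, (a) gives $\alpha[x,[x,y]]\in\mathbb Q_p[z,[x,y]]$, so $\alpha=0$. Thus $\Phi_0\cdot f$ is group-like without linear terms, satisfies the pentagon, and has $xy$-coefficient $1/24$. By Furusho's theorem that the pentagon implies the hexagons [F1], it is an associator with parameter $1$. ∎

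## 5. Proof of Theorem A

It remains to check (a) and (b). Closely related computations appear in [AKKN, K, HR, Re]. We give proofs because we need group-level statements with no symmetry assumption.

### 5.1. The hypotheses in de Rham terms

Define $\mu:U\to U$ by $\mu(1)=\mu(x)=\mu(y)=0$ and
$$\mu(ab)=\mu(a)b+a\mu(b)+\eta(a,b).$$
Thus $\mu$ sums over all ways of contracting one factor $xx$ to $x$ or $yy$ to $y$. Put $\mathcal La=\mu(a)+a^y+a_x$.

**Lemma 5.** *Let $\Phi$ be group-like without linear terms. Its pentagon defect lies in $\exp[\mathfrak n,\mathfrak n]$ if and only if*
$$\mathcal L\Phi\in\mathbb Q_p[[y]]\,\Phi+\Phi\,\mathbb Q_p[[x]].\tag{R}$$

*Proof.* Define operators on pairs $(a,b)\in U\oplus U$ by
$$t_{12}:(xa,0),\quad t_{24}:(ya,0),\quad t_{23}:(0,a),\quad t_{13}:(0,xb-xa^x),\quad t_{34}:(0,yb-ya^y).$$
They satisfy $[t_{12},t_{34}]=[t_{13},t_{24}]=0$ and the braid relations on $\{1,2,3\}$ and on $\{2,3,4\}$. These relations present $\mathfrak t_4$ modulo its centre.

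The ideal $[\mathfrak n,\mathfrak n]$ acts by zero, and $a(\mathrm{ad}\,t_{13},\mathrm{ad}\,t_{34})t_{23}$ sends $(1,0)$ to $(0,a)$. So the vector $(1,0)$ detects $\mathfrak n/[\mathfrak n,\mathfrak n]$. Applying the factors in turn gives
$$\Phi_{1,2,34}\Phi_{12,3,4}(1,0)=\Phi_{1,2,34}(1,\Phi_x)=(\Phi,\ \Phi_x+\Phi^y),$$
$$\Phi_{2,3,4}\Phi_{1,23,4}\Phi_{1,2,3}(1,0)=(\Phi,\ -\mu\Phi+\Phi\,\alpha(x)+\beta(y)\Phi),$$
where the series $\alpha$ and $\beta$ come from $\Phi_{1,2,3}$ and $\Phi_{2,3,4}$.

The defect therefore sends $(1,0)$ to $(1,E)$, where $\Phi E=\mathcal L\Phi-\Phi\alpha(x)-\beta(y)\Phi$. If $E=0$, then (R) holds.

Conversely, (R) gives $E=\alpha_1(x)+\Phi^{-1}\beta_1(y)\Phi$ for some series $\alpha_1,\beta_1$. Erasing strand $1$ or $4$ kills the defect, so $E$ vanishes at $x=0$ and at $y=0$. Then $\alpha_1=-\beta_1$ is constant, and $E=0$. ∎

By §2.3, **condition (b) is equivalent to (R) for $\Phi=\Phi_0\cdot f$.**

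For (a), recall Racinet's product $g\circledast\Phi=a_g(\Phi)g$, where $a_g(x)=gxg^{-1}$ and $a_g(y)=y$. If $g=\exp_\circledast\psi$, then $a_g=\exp d_\psi$, where $d_\psi(x)=[\psi,x]$ and $d_\psi(y)=0$. The map $\Phi\mapsto g\circledast\Phi$ is the exponential of $\Phi\mapsto d_\psi\Phi+\Phi\psi$ [Ra, EF2].

**Lemma 6.** *Let $f\in[\Gamma,\Gamma]$. If $\Phi_0\cdot f=(\exp_\circledast\psi)\circledast\Phi_0$ with $[y,\psi]\in[z,\mathfrak f]$, then (a) holds.*

*Proof.* Put $g=\exp_\circledast\psi$. Up to an inner derivation, $d_\psi$ kills $z$. So $a_g$ preserves the conjugacy class of $e^z$, which contains $j(XY)$. The hypothesis gives $j(fXf^{-1}Y)=a_g(j(XY))$. Apply Lemma 2. ∎

### 5.2. Double shuffle

Let $\mathcal W=\mathbb Q_p\oplus Uy$. This algebra is topologically free on $y_n=-x^{n-1}y$. Its coproduct is $y_n\mapsto\sum_iy_i\otimes y_{n-i}$, with $y_0=1$. Let $\pi:U\to\mathcal W$ be the projection with kernel $Ux$.

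An element $\Phi\in\mathsf{DMR}_\lambda$ is group-like in $U$ without linear terms, and $c(y)\pi\Phi$ is group-like in $\mathcal W$ for a certain invertible series $c$ [Ra, EF2].

**Lemma 7.** *Every $\Phi\in\mathsf{DMR}_\lambda$ satisfies (R), over any commutative $\mathbb Q_p$-algebra.*

*Proof.* Let $\partial_n$ be the derivation of $\mathcal W$ with $\partial_ny_k=y_{k-n}$, taken to be zero for $k<n$. It is the coproduct followed by the coefficient of $y_n$ in the second factor. So it multiplies group-like elements by scalars. Put $\partial^s=\sum_n(-s)^{n-1}\partial_n$. Since $\partial^sy=-1$, there are series $\alpha,\beta$ with
$$\partial^s\pi\Phi=(\beta(y)+\alpha(s))\,\pi\Phi .$$

Let $\tau_s$ be the substitution $x\mapsto x+s$, and let $\partial$ be its derivative at $s=0$. As $\Phi$ is group-like without linear terms, $\tau_s\Phi=\Phi$.

The series $\mathcal Y(T)=\sum_ny_nT^{-n}$ satisfies $\tau_s\mathcal Y(T)=\mathcal Y(T-s)$ and $\partial^s\mathcal Y(T)=(T+s)^{-1}\mathcal Y(T)$. Hence $\tau_s\partial_1=\partial^s\tau_s$ on $\mathcal W$.

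For a word $a\in\mathcal W$ and $k\ge0$, counting deletions in each block of equal letters gives $(\partial-\mathcal L)(ax^k)=\partial_1(a)x^k$. Also $\pi\tau_s(ax^k)=\tau_s(a)s^k$, so $\pi\tau_s$ is injective. Therefore
$$-\pi\tau_s\mathcal L\Phi=\partial^s\pi\Phi=\pi\tau_s\big(\beta(y)\Phi+\Phi\alpha(x)\big),$$
and (R) follows. ∎

The next lemma is known [S2, EF4, Re]. The use of word reversal is in the spirit of [Re].

**Lemma 8.** *If $\psi$ lies in the Lie algebra $\mathfrak{dmr}_0$, then $[y,\psi]\in[z,\mathfrak f]$.*

*Proof.* Take $\psi$ homogeneous of degree $n$. Lemma 7 over the dual numbers shows that $\mu\psi+\psi^y+\psi_x$ lies in the span of $x^{n-1}$ and $y^{n-1}$. Reversing words multiplies $\psi$ by a sign, so the same is true of $\mu\psi+\psi_y+\psi^x$. Hence it is true of the difference
$$E=(\psi_y-\psi_x)-(\psi^y-\psi^x).$$
The coefficient of $x^{n-1}$ in $E$ is $(1+(-1)^n)(\psi|x^{n-1}y)$. It vanishes because $\mathfrak{dmr}_0$ has no depth-one terms in even weight [Ra, §3.3]. So $E$ is a multiple of $y^{n-1}$.

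Substituting $x=z-y$ in the first and last letters gives $[y,\psi]\equiv yEy$ modulo $zU+Uz$. Setting $z=0$ shows $E=0$. Now apply Lemma 3. ∎

*Proof of Theorem A(1).* The inclusion $\mathrm{GT}_p\subset\mathrm{DMR}_p^{\rm B}$ is known [EF3]. Conversely, take $(\lambda,f)\in\mathrm{DMR}^{\rm B}_p$. The map $\mathrm{GT}_p\to\mathbb Z_p^\times$ is onto, because on Galois elements it is the cyclotomic character [Dr, I]. Multiplying by an element of $\mathrm{GT}_p$, we may assume $\lambda=1$.

Then $\Phi=\Phi_0\cdot f$ lies in $\mathsf{DMR}_1(\mathbb Q_p)$. It has no linear terms, so $f\in[\Gamma,\Gamma]$. Lemmas 7 and 5 give (b).

By Racinet's theorem, $\mathsf{DMR}_1$ is a torsor under $\exp_\circledast\mathfrak{dmr}_0$ [Ra, Théorème I], and it contains $\Phi_0$ [F2, EF2]. So Lemmas 8 and 6 give (a). Theorem B applies. ∎

### 5.3. Kashiwara–Vergne

The Lie algebra $\mathfrak{krv}$ consists of the derivations $D(x)=[x,a]$, $D(y)=[y,b]$, with $a,b\in\mathfrak f$, such that $D(z)=0$ and
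$$\mathrm{tr}(a_xx+b_yy)=\mathrm{tr}\big(r(z)-r(x)-r(y)\big)$$
for some series $r$. Here $\mathrm{tr}$ is the projection to cyclic words. Up to inner automorphisms, $\mathsf{KV}(\mathbb Q_p)$ is $j^{-1}\exp(\mathfrak{krv})\,j$ [AT, AET]. The degree-one part of $\mathfrak{krv}$ is inner, so we may take $a,b$ without linear terms.

*Proof of Theorem A(2).* Let $D$ correspond to $f$. Put $\psi=b-a$ and
$$S(e)=D(e)+be-ea=d_\psi e+e\psi .$$
Put $\Phi=\Phi_0\cdot f$ and $\Phi'=e^S\Phi_0=(\exp_\circledast\psi)\circledast\Phi_0$. The hypothesis says that the pairs $({}^{\Phi}e^x,e^y)$ and $({}^{\Phi'}e^x,e^y)$ are conjugate. Neither series has linear terms, so $\Phi=\Phi'$. Since $[y,\psi]=-[z,a]$, Lemma 6 gives (a).

For (b), first take $a,b$ homogeneous of degree $k$. The equation $D(z)=0$ reads $xa+yb=ax+by$. Comparing first and last letters gives
$$a^x=a_x,\qquad a^y=b_x,\qquad b^x=a_y,\qquad b^y=b_y .$$
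These identities show, by a check on generators, that $D$ preserves $\eta$. So $D'=\mu D-D\mu$ is a derivation. It sends $x$ to $[x,a']$ and $y$ to $[y,b']$, where $a'=\mu a+a^x$ and $b'=\mu b+b^y$. The same identities give
$$\begin{aligned}
\mu(Se)-S(\mu e)&=D'e+\mu(b)e-e\mu(a)+\eta(b,e)-\eta(e,a),\\
(Se)^y-S(e^y)&=b^ye-\eta(b,e)-\varepsilon(e)a^y,\\
(Se)_x-S(e_x)&=-ea_x+\eta(e,a)+\varepsilon(e)b_x .
\end{aligned}$$
Adding them, we get $[\mathcal L,S]e=D'e+b'e-ea'$.

The element $xa+yb$ is invariant under cyclic rotation of words. So $xa'+yb'=\mu(xa+yb)$ is the sum of the cyclic rotations of $xa^x+yb^y$. By the trace condition, this equals $\alpha(z^k-x^k-y^k)$ for a scalar $\alpha$. Hence
$$a'=\alpha(z^{k-1}-x^{k-1}),\qquad b'=\alpha(z^{k-1}-y^{k-1}),\qquad [\mathcal L,S]e=\alpha(ex^{k-1}-y^{k-1}e).$$

Now sum over degrees. The operator $S$ commutes with left multiplication by $y$ and with right multiplication by $x$. It therefore commutes with $[\mathcal L,S]$, so $\mathcal Le^S=e^S(\mathcal L+[\mathcal L,S])$. Thus $e^S$ preserves (R). Since $\Phi_0$ satisfies (R) by Lemma 5, so does $\Phi$. This gives (b), and Theorem B applies. ∎

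### 5.4. Proof of Corollary C

Part (1) is immediate from Theorem A.

For (2), taking leading terms embeds $\bigoplus_n(G^n/G^{n+1})\otimes\mathbb Q_p$ in $\mathfrak{grt}_1\otimes\mathbb Q_p$, because $G=\mathrm{GT}_p$. The latter is free on one generator in each odd degree $\ge3$ [O, W]. The subalgebra coming from the Galois image is free on generators of the same degrees [HM, Br]. So all three Lie algebras coincide. The Galois image therefore has finite index in each $G^n/G^{n+1}$, and it surjects onto $\mathbb Z_p^\times$. This proves (2).

It also shows that the Zariski closure of $G$ is $\mathsf{GT}_{\mathbb Q_p}$, which proves (3). ∎

## References

* [AET] A. Alekseev, B. Enriquez, C. Torossian, *Drinfeld associators, braid groups and explicit solutions of the Kashiwara–Vergne equations*, Publ. Math. IHÉS 112 (2010).
* [AKKN] A. Alekseev, N. Kawazumi, Y. Kuno, F. Naef, *The Goldman–Turaev Lie bialgebra in genus zero and the Kashiwara–Vergne problem*, Adv. Math. 326 (2018).
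* [AT] A. Alekseev, C. Torossian, *The Kashiwara–Vergne conjecture and Drinfeld's associators*, Ann. of Math. 175 (2012).
* [Ba] H. Bachmann, *Multiple zeta values*, arXiv:2608.02230.
* [BN] D. Bar-Natan, *On associators and the Grothendieck–Teichmüller group I*, Selecta Math. 4 (1998).
* [Br] F. Brown, *Mixed Tate motives over $\mathbb Z$*, Ann. of Math. 175 (2012).
* [Dr] V. Drinfeld, *On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$*, Leningrad Math. J. 2 (1991).
* [EF2] B. Enriquez, H. Furusho, *The Betti side of the double shuffle theory. II*, arXiv:1807.07786.
* [EF3] B. Enriquez, H. Furusho, *The Betti side of the double shuffle theory. III*, arXiv:1908.00444.
* [EF4] B. Enriquez, H. Furusho, *Double shuffle Lie algebra and special derivations*, arXiv:2505.02265.
* [F1] H. Furusho, *Pentagon and hexagon equations*, Ann. of Math. 171 (2010).
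* [F2] H. Furusho, *Double shuffle relation for associators*, Ann. of Math. 174 (2011).
* [Hi] M. Hirose, *Confluence relations, Hoffman basis over $\mathbb Z_{(2)}$, and the Deligne–Drinfeld conjecture*, arXiv:2610.23719.
* [HM] R. Hain, M. Matsumoto, *Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$*, Compositio Math. 139 (2003).
* [HR] M. Howarth, M. Ren, *Polylogarithmic characterizations of the reduced coaction Lie algebra and the double shuffle Lie algebra, and their relation to the Kashiwara–Vergne Lie algebra*, arXiv:2509.20275.
* [I] Y. Ihara, *On the embedding of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ into $\widehat{GT}$*, LMS Lecture Note Ser. 200 (1994).
* [K] Y. Kuno, *Emergent version of Drinfeld's associator equations*, arXiv:2504.02549.
* [M] N. Markarian, *Multiplicative convolution and double shuffle relations*, arXiv:2604.26357.
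* [O] OpenAI, *The Deligne–Drinfeld conjecture*, preprint (2026), github.com/openai/math.
* [Ra] G. Racinet, *Doubles mélanges des polylogarithmes multiples aux racines de l'unité*, Publ. Math. IHÉS 95 (2002).
* [Re] M. Ren, *Double shuffle relations and double antipodes*, arXiv:2607.28163.
* [RZ] L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.
* [S1] L. Schneps, *Double shuffle and Kashiwara–Vergne Lie algebras*, J. Algebra 367 (2012).
* [S2] L. Schneps, *The double shuffle Lie algebra injects into the Kashiwara–Vergne Lie algebra*, arXiv:2504.14293.
* [W] T. Willwacher, *The Deligne–Drinfeld conjecture after OpenAI*, arXiv:2610.15592.
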